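\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.9in, bottom=0.9in, left=1.2in, right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
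\DeclareMathOperator{\divi}{div}

\title{Theta characteristics and zeta functions of plane curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2013, Cais, Ellenberg and Zureick-Brown gave a random model which predicts how the $a$-number of a curve over a fixed finite field is distributed. An older prediction, going back to Katz-Sarnak, is that the zeta function of such a curve almost never vanishes at the central point.

For smooth plane curves of degree tending to infinity, we bound the average number of theta characteristics by counting symmetric matrices of forms. In characteristic $2$, this determines the limiting distribution of the $a$-number, which agrees with the random model. In particular, the proportion of ordinary plane curves over $\FF_2$ tends to $0.4194\ldots$

Over every finite field, we deduce that asymptotically at least one third of the smooth plane curves have non-zero central value.
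\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zeta functions of plane curves}

The zeta function of a curve over a finite field records its number of points over every finite extension. Fix $k=\FF_q$ and let $\sS_d$ be the set of smooth curves of degree $d$ in $\PP^2_k$. For $C\in\sS_d$, we have
$$
\zeta_C(s)=\frac{L(s,C)}{(1-q^{-s})(1-q^{1-s})},
$$
where $L(s,C)$ is a polynomial in $q^{-s}$ whose zeros lie on the line $\mathrm{Re}(s)=\frac12$. We write $\Prob_d$ and $\Avg_d$ for proportions and averages over $\sS_d$.

When $q\to\infty$, the distribution of these zeros is governed by monodromy. In this paper $q$ is \emph{fixed} and $d\to\infty$. Poonen's sieve \cite{Poo} then controls statistics which depend on finitely many closed points, such as $\#C(k)$ \cite{BDFL}. The central value $L(\frac12,C)$ is not of this kind. The density predictions of Katz-Sarnak \cite{KS} lead to the following analogue of Chowla's conjecture.

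\begin{conj}\label{conj:central}
Over any finite field, $\lim_{d\to\infty}\Prob_d\big(L(\tfrac12,C)\neq0\big)=1$.
\end{conj}

Results of this kind are known for cyclic covers of the line.
\begin{itemize}
\item Bui-Florea \cite{BF} proved non-vanishing for more than $94\%$ of the hyperelliptic ensemble.
\item Ellenberg-Li-Shusterman \cite{ELS} bounded the proportion of hyperelliptic curves with a given zero by counting torsion points on Jacobians. Their bound tends to $0$ as $q$ runs through the powers of a fixed prime.
\item David-Florea-Lal\'in \cite{DFL} obtained a positive proportion of non-vanishing for cubic characters.
\end{itemize}
For plane curves, we are not aware of an earlier proof, for any $q$, that the proportion in Conjecture \ref{conj:central} is bounded away from zero.

\subsection{$a$-numbers of plane curves}

The $a$-number $a(C)$ is the dimension of the kernel of the Cartier operator on $H^0(C,\omega_C)$. It is zero precisely when $C$ is ordinary. Cais, Ellenberg and Zureick-Brown \cite{CEZB} showed that a random principally quasi-polarized $p$-divisible group over $\FF_q$ has $a$-number $h$ with limiting probability
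\begin{equation}\label{pi}
\pi_h:=q^{-\binom{h+1}{2}}\prod_{i=1}^{h}(1-q^{-i})^{-1}\prod_{i\geqslant1}(1+q^{-i})^{-1}.
\end{equation}
They asked which families of curves follow this law, and tested it numerically on hyperelliptic curves and on plane curves. For plane curves, their heuristic reads as follows.

\begin{conj}\emph{(cf.~\cite{CEZB})}\label{conj:a}
For all $h\geqslant0$, we have $\lim_{d\to\infty}\Prob_d\big(a(C)=h\big)=\pi_h$.
\end{conj}

Earlier theorems again concern covers of the line. Sankar \cite{San} studied the proportion of ordinary Artin-Schreier and superelliptic curves, and Garton-Thunder-Weir \cite{GTW} treated $a$-numbers of hyperelliptic curves in characteristic $3$. Those families do not follow \eqref{pi}.

\subsection{Theta characteristics of plane curves}

We approach both conjectures through one counting problem. A \emph{theta characteristic} on $C$ is the isomorphism class of a line bundle $\theta$, defined over $k$, such that $\theta^{\otimes 2}\cong\omega_C$. Denote the Jacobian of $C$ by $J_C$. Our main result is proved in Section \ref{sec:main}.

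\begin{thm}\label{mainthm}
Let $k=\FF_q$ be any finite field and let $h\geqslant0$.
\begin{enumerate}
\item We have $\limsup_{d\to\infty}\Avg_d\#\{\theta: h^0(\theta)=h\}\leqslant q^h\pi_h$.
\item We have
$$
\limsup_{d\ \mathrm{even}}\,\Avg_d\#J_C(k)[2]\leqslant2,\qquad
\limsup_{d\ \mathrm{odd}}\,\Avg_d\#J_C(k)[2]\leqslant3.
$$
\item If $q$ is even, then $\lim_{d\to\infty}\Prob_d\big(a(C)=h\big)=\pi_h$.
\end{enumerate}
\end{thm}

By a construction of Dixon \cite{Dix}, put in general form by Beauville \cite{Bea2}, a theta characteristic is the cokernel of a symmetric matrix of forms whose determinant defines $C$. We show that only one shape of matrix matters for each value of $h^0(\theta)$, and we bound the probability that a matrix of this shape has smooth determinant. This yields upper bounds. In characteristic $2$, every curve has a canonical theta characteristic, for which $h^0=a(C)$, and the corresponding matrices satisfy $a(C)$ linear conditions. The resulting upper bounds add up to exactly $1$, so all of them are attained.

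Bounding torsion by counting orbits is the method of Bhargava-Shankar \cite{BS}. It was carried out over function fields by H\`{\^o}-L\^e H\`ung-Ng\^o \cite{HLN}, and for pairs of symmetric matrices by Ho-Shankar-Varma \cite{HSV}. In those works the representation is fixed and the height grows, whereas here the size of the matrices grows. Our dimension count for special shapes is a symmetric counterpart of the one for splitting types due to Larson-Vemulapalli \cite{LV}. We study kernels of random symmetric matrices through their moments, following Wood \cite{Woo}. The relation between symmetric determinantal representations and ordinary curves in characteristic $2$ appears in work of Ishitsuka-Ito \cite{II}.

\subsection{Applications}

Part (3) of the theorem has the following consequence.

\begin{cor}\label{cor:a}
Conjecture \ref{conj:a} is true over every finite field of characteristic $2$. In particular, the proportion of ordinary curves in $\sS_d$ tends to $\prod_{i\geqslant1}(1+q^{-i})^{-1}$.
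\end{cor}

Some values are listed in Appendix \ref{tables}. In Section \ref{sec:central}, we deduce a non-vanishing result over all finite fields.

\begin{cor}\label{cor:central}
As $d\to\infty$, we have
$$
\Prob_d\big(L(\tfrac12,C)\neq0\big)\geqslant o(1)+
\begin{cases}
2/3 & \text{if $q$ is odd and $d$ is even},\\
1/3 & \text{if $q$ is odd and $d$ is odd},\\
\prod_{i\geqslant1}(1+q^{-i})^{-1} & \text{if $q$ is even}.
\end{cases}
$$
The last constant exceeds $0.41$ and tends to $1$ as $q\to\infty$.
\end{cor}

\begin{rmk}
We do not reach the proportion $1$ of Conjecture \ref{conj:central}, and we do not treat Conjecture \ref{conj:a} for odd $q$. We also do not prove lower bounds matching Theorem \ref{mainthm}(2). The constants $2$ and $3$ are the expected ones: they are the numbers of monodromy orbits on the $2$-torsion for complex plane curves of large even and odd degree \cite{Bea1}.
\end{rmk}

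\section{Background}

\subsection{Counting plane curves}

Let $R=k[x,y,z]$ and $\fm=(x,y,z)$. Put $\rho(t)=\dim R_t$, which is zero for $t<0$, and
$$
N=\rho(d)-1=\tfrac12d(d+3).
$$
For a closed point $w\in\PP^2$, let $q_w=\#k(w)$. The zeta function of $\PP^2$ is given by
$$
\zeta(s)^{-1}=\prod_w(1-q_w^{-s})=(1-q^{-s})(1-q^{1-s})(1-q^{2-s}).
$$
By \cite[Thm.~1.1]{Poo}, the proportion of forms in $R_d$ defining a smooth curve tends to $\zeta(3)^{-1}$. Hence
\begin{equation}\label{poonen}
\#\sS_d\sim\frac{q^N}{(1-q^{-1})\,\zeta(3)}.
\end{equation}

Write $\gamma(n)=\prod_{i=1}^n(1-q^{-i})$ for $0\leqslant n\leqslant\infty$. Then $\#\mathrm{GL}_n(k)=q^{n^2}\gamma(n)$, and $\gamma(n)>\frac14$ for all $n$ and $q$. We use Euler's identities, valid for $0<t<1$:
\begin{align}
\sum_{n\geqslant0}\frac{\lambda^n\,t^{\binom{n+1}{2}}}{(1-t)\cdots(1-t^n)}&=\prod_{i\geqslant1}(1+\lambda t^i),\label{euler1}\\
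\sum_{n\geqslant0}\frac{(-t)^n}{(1-t)\cdots(1-t^n)}&=\prod_{i\geqslant1}(1+t^i)^{-1}=\prod_{i\geqslant 1\ \mathrm{odd}}(1-t^i).\label{euler2}
\end{align}
Taking $t=q^{-1}$ and $\lambda=1,q$ in \eqref{euler1} gives
\begin{equation}\label{sums}
\sum_{h\geqslant0}\pi_h=1,\qquad\sum_{h\geqslant0}q^h\pi_h=2.
\end{equation}

\subsection{Theta characteristics over finite fields}\label{sec:theta}

Let $C$ be a smooth projective geometrically connected curve over $k$.

Suppose first that $q$ is even. We recall a construction from \cite{Mum,SV}. For a non-square $\varphi\in k(C)$, we have $k(C)=k(C)^2\oplus k(C)^2\varphi$. So the exact differentials, which form the kernel of the Cartier operator, are the $\psi^2d\varphi$ with $\psi\in k(C)$. Applying this to local parameters shows that non-zero exact differentials have even order everywhere. Thus $\divi(d\varphi)=2E$, and
$$
\theta_{\can}:=\oO_C(E)
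$$
is a theta characteristic which does not depend on $\varphi$. The map $\psi\mapsto\psi^2d\varphi$ is a bijection from $H^0(\oO_C(E))$ to the set of regular exact differentials. Therefore
\begin{equation}\label{a=h0}
a(C)=h^0(\theta_{\can}).
\end{equation}
Every scalar is a square. Hence, under \emph{any} isomorphism $\theta_{\can}^{\otimes2}\cong\omega_C$, the square of a rational section is exact.

The next statement is classical, see \cite{Ati}.

\begin{prop}\label{prop:exist}
For any $q$, the number of theta characteristics on $C$ equals $\#J_C(k)[2]$.
\end{prop}
\begin{proof}
It suffices to produce one, and we may assume that $q$ is odd. By \cite{Mum}, theta characteristics on $C_{\kb}$ correspond Galois equivariantly to quadratic forms on $J_C(\kb)[2]$ whose polar form is the Weil pairing. Let $Q$ be such a form and let $F$ be the Frobenius. The function $Q\circ F-Q$ is linear and vanishes on $\ker(F-1)$, so it equals $l\circ(F-1)$ for a linear form $l$. Then $Q+l$ is invariant. The corresponding line bundle descends to $k$, because $\mathrm{Br}(k)=0$.
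\end{proof}

\section{Resolutions}

\subsection{Symmetric matrices}

Let $C=\{f=0\}\in\sS_d$ and let $\theta$ be a theta characteristic on $C$. The graded module $\Gamma=\bigoplus_nH^0(C,\theta(n))$ has minimal generators
$$
s_i\in H^0(C,\theta(1-e_i)),\qquad i=1,\ldots,\ell.
$$
We call the multiset of integers $\be=\{e_1,\ldots,e_\ell\}$ the \emph{type} of $(C,\theta)$. Let $b_j$ be the multiplicity of $j$ in $\be$. Denote by $\mM_\be$ the vector space of symmetric $\ell\times\ell$ matrices $A$ with
$$
A_{ij}\in\fm\cap R_{e_i+e_j+1}.
$$
In particular $A_{ij}=0$ when $e_i+e_j<0$.

Choose an isomorphism $\iota\colon\theta^{\otimes2}\to\oO_C(d-3)$. Since $R/f=\bigoplus_nH^0(\oO_C(n))$, we can lift the products $\iota(s_is_j)$ to a symmetric matrix $\Sigma$ of forms, with $\deg\Sigma_{ij}=d-1-e_i-e_j$. The following is Dixon's construction \cite{Dix,Bea2}. We give a proof because we need to keep track of the choices.

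\begin{prop}\label{prop:dixon}
For every choice of $\iota$, $(s_i)$ and $\Sigma$, the matrix $A=f\Sigma^{-1}$ exists and lies in $\mM_\be$. It gives a minimal resolution
\begin{equation}\label{resolution}
0\to\bigoplus_iR(-e_i-2)\xrightarrow{\ A\ }\bigoplus_iR(e_i-1)\to\Gamma\to0,
\end{equation}
and $\det A\in k^*f$. In particular $\sum_i(2e_i+1)=d$.
\end{prop}
\begin{proof}
The module $\Gamma$ has depth $2$ and rank $0$, so the minimal relations among the $s_i$ are the columns of a square matrix $B$ with entries in $\fm$. Since $\theta$ is a line bundle on $C$, we have $\det B\in k^*f$. Moreover $B^T\Sigma\equiv0$ modulo $f$, so $U=f^{-1}B^T\Sigma$ has entries in $R$.

Homomorphisms $\Gamma\to R/f$ correspond to vectors $\xi\in R^\ell$, taken modulo $f$, with $B^T\xi\equiv0$. The rule $\xi\mapsto f^{-1}B^T\xi$ defines a map
$$
\Hom_R(\Gamma,R/f)\to R^\ell/B^TR^\ell,
$$
which is surjective, as one sees from the adjugate of $B^T$. Now $\Hom_R(\Gamma,R/f)=\bigoplus_nH^0(\theta^{-1}(n))$. Via $\iota$, this module is generated by the multiplications by the $s_j$, that is, by the columns of $\Sigma$. Hence the columns of $U$ generate $R^\ell/B^TR^\ell$, and $U$ is invertible by the graded Nakayama lemma. The matrix $A=B(U^T)^{-1}$ is again a minimal relation matrix, and $\Sigma A=f\cdot\mathrm{id}$. So $A$ is symmetric and its entries have the stated degrees.
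\end{proof}

\begin{exam}\label{exam}
Two kinds of types play a special role.
\begin{itemize}
\item For $0\leqslant h\leqslant d/3$, the \emph{generic} type $\be_h$ has $b_1=h$, $b_0=d-3h$ and no other elements. By \eqref{resolution}, we then have $h^0(\theta)=h$.
\item For odd $d$, the \emph{cyclic} type is $\{\frac{d-1}{2}\}$. It occurs exactly for $\theta=\oO_C(\frac{d-3}{2})$.
\end{itemize}
All other types are called \emph{special}.
\end{exam}

When $q$ is even, $R$ is a free module over its subring of squares, with basis the eight squarefree monomials. For $g\in R$, define $\kappa(g)\in R$ by requiring that $\kappa(g)^2$ is the coefficient of $xyz$ in this basis. The map $\kappa$ is additive and satisfies $\kappa(g_1^2g_2)=g_1\kappa(g_2)$.

\begin{prop}\label{prop:cartier}
Let $q$ be even, $d\geqslant2$ and $\theta=\theta_{\can}$. Suppose $e_i\geqslant0$ for all $i$. Then every matrix $A$ of Proposition \ref{prop:dixon} satisfies $\kappa(A_{jj})=0$ for all $j$.
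\end{prop}
\begin{proof}
We work in the chart $z=1$. After exchanging $x$ and $y$ if necessary, $f_y\neq0$, and $g\mapsto g\,dx/f_y$ identifies $\oO_C(d-3)$ with $\omega_C$. By St\"ohr-Voloch \cite[Thm.~1.1]{SV}, the Cartier operator in characteristic $2$ is given by
$$
g\,\frac{dx}{f_y}\mapsto\Big(\frac{\partial^2(fg)}{\partial x\,\partial y}\Big)^{1/2}\frac{dx}{f_y}.
$$
The differential $\Sigma_{ii}\,dx/f_y$ is the square of a rational section of $\theta_{\can}$, so it is exact. The form $f\Sigma_{ii}$ has odd degree. Hence a monomial in it with odd exponents of $x$ and $y$ also has odd exponent of $z$. It follows that $\kappa(f\Sigma_{ii})$ vanishes on $C$. Its degree is $d-2-e_i<d$, so $\kappa(f\Sigma_{ii})=0$.

On the diagonal of $fA=A\Sigma A$ the mixed terms cancel in pairs. Thus
$$
f^2A_{jj}=\sum_iA_{ji}^2\,f\Sigma_{ii}.
$$
Applying $\kappa$ gives $f\,\kappa(A_{jj})=0$.
\end{proof}

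Let $T(\be)$ be the number of pairs $(C,\theta)$ of type $\be$. Let $P(\be)$ be the proportion of $A\in\mM_\be$ whose determinant defines a smooth curve. For even $q$, let $T^{\can}(\be)$ count the pairs with $\theta=\theta_{\can}$, and let $P^{\can}(\be)$ be the proportion of $A\in\mM_\be$ which have smooth determinant and satisfy $\kappa(A_{jj})=0$ for all $j$. Finally, put
\begin{align*}
D(\be)&=\sum_{i\leqslant j}\rho(e_i+e_j+1)-\sum_{i,j}\rho(e_i-e_j)+\sum_{i<j}\rho(-e_i-e_j-1),\\
u'(\be)&=\sum_{j\geqslant0}b_j\,b_{-j-1}.
\end{align*}

\begin{prop}\label{prop:mass}
For any type $\be$, we have
$$
T(\be)\leqslant q^{D(\be)-u'(\be)}\,\frac{P(\be)}{\prod_j\gamma(b_j)}.
$$
If $q$ is even, $d\geqslant2$ and all $e_i\geqslant0$, the same holds with $T^{\can}$ and $P^{\can}$ in place of $T$ and $P$.
\end{prop}
\begin{proof}
Let $G=\Aut\big(\bigoplus_iR(e_i-1)\big)$ and write $\rho_{ij}=\rho(-e_i-e_j-1)$. Fix $(C,\theta)$ and $f$. We count the choices in Proposition \ref{prop:dixon}.
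\begin{itemize}
\item There are $q-1$ choices of $\iota$.
\item The group $G$ acts transitively on the tuples $(s_i)$. By \eqref{resolution}, the stabilizer consists of the matrices $\mathrm{id}+AH$ with $\deg H_{ij}=-e_i-e_j-1$. All of these are invertible, since $A$ has entries in $\fm$. So there are $\#G\cdot q^{-\sum_{i,j}\rho_{ij}}$ tuples.
\item There are $q^{\sum_{i\leqslant j}\rho_{ij}}$ symmetric lifts $\Sigma$.
\end{itemize}
The matrix $A$ determines $\Sigma$, and hence all products $\iota(s_is_j)$. If $\iota',(s_i')$ give the same products, then $\lambda=s_1'/s_1$ has constant square. So $\lambda\in k^*$, $\iota'=\lambda^{-2}\iota$ and $s'_i=\lambda s_i$. Therefore $(C,\theta)$ gives rise to at least
$$
\#G\cdot q^{-\sum_{i<j}\rho_{ij}}
$$
matrices with smooth determinant. Distinct pairs give distinct matrices, by \eqref{resolution}. The first assertion now follows from
$$
\#G=q^{\sum_{i,j}\rho(e_i-e_j)}\prod_j\gamma(b_j),\qquad
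\dim\mM_\be=\sum_{i\leqslant j}\rho(e_i+e_j+1)-u'(\be).
$$
The second follows in the same way, using Proposition \ref{prop:cartier}.
\end{proof}

\subsection{Special types I}

In this subsection and the next, we show that special types are negligible. Let $\be$ be the type of some pair $(C,\theta)$ and put $M=\max_ie_i$. Since $d>0$, we have $M\geqslant0$.

\begin{prop}\label{prop:complete}
There are integers $g_0,\ldots,g_{M-1}\geqslant1$ with the following property. Adding $g_j$ copies of $\{j,-j-1\}$ to $\be$, for each $j$, produces a multiset $\ba=\{a_1,\ldots,a_d\}$ of $d$ integers in $[-M,M]$ with $\ba=-\ba$. Moreover $D(\be)=N-u(\be)$, where
$$
u(\be)=\#\{i<j: a_i+a_j\geqslant2\}-\sum_i(2a_i-2)_+
$$
and $t_+=\max(t,0)$.
\end{prop}
\begin{proof}
For $j\geqslant0$, let $\alpha_j=\#\{i:e_i\leqslant-j-1\}$, $\beta_j=\#\{i:e_i\geqslant j+1\}$ and $g_j=\beta_j-\alpha_j$. The $\alpha_j$ rows of $A$ with $e_i\leqslant-j-1$ have non-zero entries in at most $\beta_j$ columns. Since $\det A\neq0$, we get $g_j\geqslant0$. In particular $\alpha_j=g_j=0$ for $j\geqslant M$.

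Let $j<M$, so that $\beta_j>0$. If $g_j=0$, then $\det A$ is, up to sign, the product of a minor of size $\beta_j$ and a minor of size $\ell-\beta_j\geqslant\alpha_j>0$. Both lie in $\fm$, which contradicts the irreducibility of $f$. So $g_j\geqslant1$.

We have $b_{j+1}+g_{j+1}=b_{-j-1}+g_j$ for all $j\geqslant0$, which says that $\ba=-\ba$. Adding $\{j,-j-1\}$ preserves $\sum_i(2e_i+1)=d$, so $\ba$ has $d$ elements.

Adding $\{j,-j-1\}$ also preserves $D$. Indeed, for each old element $e$, the first and third sums defining $D$ together gain
$$
\rho(e+j+1)+\rho(e-j)+\rho(-e-j-1)+\rho(j-e),
$$
and so does the second. From the two new elements alone, the first and third sums together gain $\rho(2j+1)+\rho(-2j-1)+2$, and so does the second. Thus $D(\be)=D(\ba)$. Using $\ba=-\ba$ and $\rho(t)-\rho(t-1)=(t+1)_+$, we find
$$
D(\ba)=\sum_{i\leqslant j}(a_i+a_j+2)_+-\sum_{i<j}(a_i+a_j+1)_+.
$$
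Substituting $t_+=t+(-t)_+$ and using $\ba=-\ba$ again gives
$$
D(\ba)=d(d+1)-\binom d2+\sum_{i\leqslant j}(a_i+a_j-2)_+-\sum_{i<j}(a_i+a_j-1)_+=N-u(\be).\qedhere
$$
\end{proof}

Let $n_j=n_{-j}$ be the multiplicity of $j$ in $\ba$. By construction,
\begin{equation}\label{bn}
b_M=n_M,\qquad 0\leqslant b_j\leqslant n_j-1\quad\text{for }-M\leqslant j<M.
\end{equation}
So $\ba$ contains every integer in $[-M,M]$. We call $\delta=d-2M-1\geqslant0$ the \emph{defect} of $\be$.

\begin{prop}\label{prop:large}
There is a constant $K$, depending only on $q$, such that for all $d$ and $\delta$ the number of pairs $(C,\theta)$ with $M\geqslant2$ and defect $\delta$ is at most $Kq^{N-\delta}$.
\end{prop}
\begin{proof}
Note that $d$ and $\delta$ determine $M$. View $\ba$ as the chain $\{-M,\ldots,M\}$ together with $\delta$ extra elements. If $t=\sum_{j=1}^M(n_j-1)$ of these are positive, then $t$ are negative and $\delta-2t$ are zero. We collect contributions to $u(\be)$.
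\begin{itemize}
\item The chain contributes $0$. Indeed, an element $j\geqslant1$ of the chain has sum at least $2$ with exactly $2j-2$ smaller elements of the chain.
\item An extra zero has sum at least $2$ with $M-1\geqslant1$ elements of the chain.
\item An extra element $j\geqslant1$ has sum at least $2$ with $M+j-1$ elements of the chain. After subtracting $2j-2$, it contributes $M-j+1$.
\item Any two positive extra elements have sum at least $2$.
\end{itemize}
All remaining contributions are non-negative, so
$$
u(\be)\geqslant\delta-2t+\binom t2+\sum_{j=1}^M(n_j-1)(M-j+1).
$$
Given $\ba$, the type $\be$ is determined by $b_{-1},\ldots,b_{-M}$, since these determine the $g_j$. By \eqref{bn}, there are at most $\prod_{j=1}^Mn_j\leqslant2^t$ possibilities. Also by \eqref{bn}, at most $2t+2$ of the $b_j$ are non-zero, so $\prod_j\gamma(b_j)^{-1}\leqslant4^{2t+2}$. Finally, summing over all $\ba$ with a given $t$, we have
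$$
\sum_\ba q^{-\sum_{j=1}^M(n_j-1)(M-j+1)}\leqslant\Big(\sum_{i\geqslant1}q^{-i}\Big)^t\leqslant1.
$$
Proposition \ref{prop:mass} now gives the result with $K=16\sum_{t\geqslant0}(32q^2)^tq^{-\binom t2}$.
\end{proof}

\subsection{Special types II}

When the defect is bounded, the dimension count is not enough. We use contact curves instead.

\begin{prop}\label{prop:small}
Defect $0$ occurs only for the cyclic type. For fixed $\delta\geqslant1$, the number of pairs $(C,\theta)$ of defect $\delta$ is $o(q^N)$ as $d\to\infty$.
\end{prop}
\begin{proof}
The lowest degree of $\Gamma$ is $1-M$. Take $0\neq s\in H^0(\theta(1-M))$. Then $\iota(s^2)$ is the restriction of a form $g$ of degree $\delta$, and
$$
\theta\cong\oO_C\big(\tfrac12\divi(g)\big)(M-1).
$$
This proves the first assertion. It also shows that $C$ and $g$ determine $\theta$. The form $g$ is squarefree: if $g_1^2$ divided $g$ with $\deg g_1>0$, then $s/g_1$ would be a non-zero element of $\Gamma$ of degree less than $1-M$.

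For fixed $\delta\geqslant1$ there are finitely many $g$, so we may fix the reduced curve $Z=\{g=0\}$. All intersection multiplicities of $C$ and $Z$ are even. In particular, $f|_Z$ has no simple zero at a smooth point of $Z$. Let $W$ be a finite set of smooth closed points of $Z$. For large $d$, the first order jets of $f|_Z$ at the points of $W$ are independent and uniformly distributed as $f$ runs through $R_d$. So the proportion of admissible $f$ is at most
$$
\prod_{w\in W}\big(1-q_w^{-1}+q_w^{-2}\big).
$$
The sum $\sum_wq_w^{-1}$ over the smooth closed points of $Z$ diverges. Hence this product can be made arbitrarily small.
\end{proof}

We summarize the outcome of this section.

\begin{prop}\label{prop:negligible}
As $d\to\infty$, the number of pairs $(C,\theta)$ of special type is $o(q^N)$. If $q$ is even, the number of curves for which $\theta_{\can}$ has cyclic type is also $o(q^N)$. Moreover, for all $h$ and $d$,
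\begin{equation}\label{uniform}
D(\be_h)=N-\binom h2,\qquad T(\be_h)\leqslant16\,q^{N-\binom h2}.
\end{equation}
\end{prop}
\begin{proof}
Special types with $M\geqslant2$ contribute $o(q^N)$ in total: Proposition \ref{prop:small} applies to each fixed defect, and Proposition \ref{prop:large} gives a summable bound which is uniform in $d$.

Now let $M\leqslant1$, and put $h=b_1$ and $c=b_{-1}$. Then $0\leqslant c\leqslant h$, $b_0=d-3h+c$ and $u(\be)=\binom h2$. By Proposition \ref{prop:mass},
$$
T(\be)\leqslant64\,q^{N-\binom h2-c(d-3h+c)}.
$$
The type is special only if $c\geqslant1$. In that case the bound is $o(q^N)$ for fixed $h$ and $c$, and we conclude by dominated convergence. For $c=0$ only two of the $b_j$ can be non-zero, which gives \eqref{uniform}.

Finally, if $\theta_{\can}$ has cyclic type, then $\kappa(f)=0$ by Proposition \ref{prop:cartier}. This imposes $\rho(\frac{d-3}2)$ independent linear conditions on $f$.
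\end{proof}

\section{Averages}

\subsection{Kernels of symmetric matrices}

Fix $h\geqslant0$ and let $m=d-3h$. A matrix in $\mM_{\be_h}$ has the form
$$
A=\begin{pmatrix}A_1&A_2\\A_2^T&A_3\end{pmatrix},
$$
where the entries of $A_i$ have degree $i$, and $A_1$, $A_3$ are symmetric of sizes $m$, $h$. In this subsection and the next, we fix $A_3$ and choose $A_1,A_2$ uniformly at random. We write $\EE$ for the expected value.

For each closed point $w\in\PP^2$, fix homogeneous coordinates $\tilde w\in k(w)^3$ and let
$$
K_w=\ker A(\tilde w)\subseteq k(w)^{m+h}.
$$
The \emph{gradient} of $v\in K_w$ is the linear form
$$
\big(v^T\partial_xA(\tilde w)v\big)\,x+\big(v^T\partial_yA(\tilde w)v\big)\,y+\big(v^T\partial_zA(\tilde w)v\big)\,z.
$$
By Euler's relation, its value at $\tilde w$ is $\sum_{i,j}(e_i+e_j+1)A_{ij}(\tilde w)v_iv_j$, which is zero because $v\in K_w$. So the gradient lies in the two-dimensional $k(w)$-space of linear forms vanishing at $\tilde w$. We call $v$, and the line it spans, \emph{regular} if the gradient is non-zero.

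Let $W$ be a finite set of closed points and $W'\subseteq W$. Choose integers $\nu_w\geqslant0$ for $w\in W$, with $\nu_w\geqslant1$ for $w\in W'$. A \emph{frame} consists of linearly independent vectors $v_{w,1},\ldots,v_{w,\nu_w}\in k(w)^{m+h}$ for each $w\in W$. Let $X$ be the number of frames such that $v_{w,i}\in K_w$ for all $w,i$, and $v_{w,1}$ is regular for all $w\in W'$.

\begin{prop}\label{prop:moments}
We have
$$
\lim_{m\to\infty}\EE(X)=\prod_{w\in W}q_w^{\binom{\nu_w}2}\prod_{w\in W'}(1-q_w^{-2}).
$$
\end{prop}
\begin{proof}
Let $I$ be the set of triples $\alpha=(w,i,\sigma)$, where $w\in W$, $1\leqslant i\leqslant\nu_w$ and $\sigma\colon k(w)\to\kb$ is a $k$-embedding. Put $\nu=\#I$ and $p_\alpha=\sigma(\tilde w)$. Two of the $p_\alpha$ are either equal or define distinct points of $\PP^2(\kb)$. For a frame, write
$$
\sigma(v_{w,i})=(v'_\alpha,v''_\alpha)\in\kb^m\oplus\kb^h.
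$$
The frame lies in the kernels if and only if, for all $\alpha\in I$,
\begin{align}
A_1(p_\alpha)v'_\alpha+A_2(p_\alpha)v''_\alpha&=0,\label{top}\\
A_2(p_\alpha)^Tv'_\alpha+A_3(p_\alpha)v''_\alpha&=0.\label{bottom}
\end{align}
The \emph{rank} of the frame is the dimension of the span of the $v'_\alpha$. Expanding in $k$-bases of the fields $k(w)$, the first $m$ coordinates of the frame form an $m\times\nu$ matrix over $k$ of the same rank. Below, we compute ranks of $k$-linear systems, and test their solvability, after extending scalars to $\kb$.

\medskip
\noindent\textbf{Case 1.} The frame has rank $\nu$. There are $(1+o(1))\,q^{(m+h)\nu}$ such frames.

Since the $v'_\alpha$ are independent, the map $A_2\mapsto(A_2(p_\alpha)^Tv'_\alpha)_\alpha$ is surjective. So \eqref{bottom} holds with probability $q^{-h\nu}$. Fix such an $A_2$ and consider the map
$$
A_1\mapsto(\xi_\alpha)_\alpha,\qquad\xi_\alpha=A_1(p_\alpha)v'_\alpha.
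$$
Write the bilinear form $A_1$ in a basis of $\kb^m$ containing the $v'_\alpha$. Then $\xi_\alpha$ is column $\alpha$ evaluated at $p_\alpha$. The only entries evaluated twice are those in positions $(\alpha,\beta)$ with $\alpha\neq\beta$ in $I$. A linear form can take arbitrary values at two distinct points. Hence the image is cut out by the independent equations
$$
(v'_\beta)^T\xi_\alpha=(v'_\alpha)^T\xi_\beta
$$
for the unordered pairs $\alpha\neq\beta$ with $p_\alpha=p_\beta$. The vectors $\xi_\alpha=-A_2(p_\alpha)v''_\alpha$ satisfy these equations, because \eqref{bottom} turns both sides into $(v''_\beta)^TA_3(p_\alpha)v''_\alpha$. Therefore \eqref{top} holds with probability
$$
q^{-m\nu}\prod_{w\in W}q_w^{\binom{\nu_w}2}.
$$
In the same basis, add to the entry $(\alpha,\alpha)$ of $A_1$ any linear form vanishing at $p_\alpha$. This preserves \eqref{top}, adds that form to the gradient of $(v'_\alpha,v''_\alpha)$, and leaves the other gradients unchanged. So, on the solutions of \eqref{top}, the gradients of the $v_{w,1}$ are independent and uniformly distributed. They are non-zero for all $w\in W'$ with probability $\prod_{w\in W'}(1-q_w^{-2})$. Thus the frames of rank $\nu$ contribute the stated limit.

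\medskip
\noindent\textbf{Case 2.} The frame has rank $r<\nu$. There are $O(q^{rm})$ such frames, with a constant independent of $m$.

The action of $\mathrm{GL}_m(k)$ preserves the distribution of $(A_1,A_2)$, so we may assume that the $v'_\alpha$ are supported in the first $r$ coordinates. Consider the linear map which sends a row $\eta\in R_1^m\oplus R_2^h$ to
$$
\big(\eta(p_\alpha)\cdot(v'_\alpha,v''_\alpha)\big)_{\alpha\in I},
$$
and let $V\subseteq\kb^I$ be its image after extending scalars. For rows $r+1,\ldots,m$ of $(A_1\ A_2)$, this map involves only the first $r$ and the last $h$ entries. These are independent and uniformly distributed. So \eqref{top} holds with probability at most $q^{-(m-r)\dim V}$.

We claim that $\dim V>r$. Let $V_0\subseteq\kb^I$ be the row space of the matrix with columns $v'_\alpha$, so $\dim V_0=r$. A linear form $l$ acts on $\kb^I$ by multiplying coordinate $\alpha$ by $l(p_\alpha)$, and $lV_0\subseteq V$. Choose $l_0$ over $\kb$ which vanishes at no $p_\alpha$. If $\dim V\leqslant r$, then $V=l_0V_0$, so $V$ is stable under all $l/l_0$. These functions separate the distinct points among the $p_\alpha$. Hence $V$ is the direct sum, over these points $p$, of its projections to the coordinates $\{\alpha:p_\alpha=p\}$. Each of these projections is surjective, because $\eta(p)$ is arbitrary and the vectors of the frame at $p$ are independent. Thus $V=\kb^I$, contradicting $r<\nu$.

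It follows that frames of rank $r$ contribute $O(q^{rm-(m-r)(r+1)})=O(q^{-m})$ to $\EE(X)$.
\end{proof}

\subsection{Smoothness of the determinant}

\begin{prop}\label{prop:smooth}
For fixed $h$ and $A_3$, the probability that $\det A$ defines a smooth curve has upper limit at most
$$
\Omega:=\frac{\gamma(\infty)}{\zeta(3)}\prod_{i\geqslant3\ \mathrm{odd}}(1-q^{-i})
$$
as $d\to\infty$.
\end{prop}
\begin{proof}
The adjugate of $A(\tilde w)$ is zero if $\dim K_w\geqslant2$. It is a non-zero multiple of $vv^T$ if $K_w$ is the line spanned by $v$. By Jacobi's formula for the derivative of a determinant, smoothness therefore implies the following condition at every closed point $w$:
\begin{equation}\label{good}
K_w=0,\quad\text{or}\quad K_w\text{ is a regular line}.
\end{equation}

We bound the indicator function of \eqref{good} by a combination of the counts in Proposition \ref{prop:moments}. Write $Q=q_w$ and let $\binom cj_Q$ be the number of $j$-dimensional subspaces of $\FF_Q^c$. For an even integer $J\geqslant0$, put
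$$
\phi(c)=\sum_{j=0}^J(-1)^jQ^{\binom j2}\binom cj_Q.
$$
Then $\phi(0)=1$. For $c\geqslant1$, the relation $\binom cj_Q=\binom{c-1}{j-1}_Q+Q^j\binom{c-1}j_Q$ makes the sum telescope to $Q^{\binom{J+1}2}\binom{c-1}J_Q\geqslant0$.

Let $Y_{w,j}$ be the number of $j$-dimensional subspaces of $K_w$. Let $Y'_{w,j}$ be the number of pairs consisting of a regular line and a $(j+1)$-dimensional subspace of $K_w$ containing it. Then
$$
\Phi_w:=\sum_{j=0}^J(-1)^jQ^{\binom j2}\big(Y_{w,j}+Y'_{w,j}\big)
=\phi(\dim K_w)+\sum_{\text{regular lines}}\phi(\dim K_w-1).
$$
This is non-negative, and it is at least $1$ when \eqref{good} holds. So, for any finite set $W$, the probability of smoothness is at most $\EE\big(\prod_{w\in W}\Phi_w\big)$.

The number of independent $j$-tuples in $K_w$ is $\#\mathrm{GL}_j(\FF_Q)\,Y_{w,j}$. The number of independent $(j+1)$-tuples with regular first vector is $(Q-1)Q^j\,\#\mathrm{GL}_j(\FF_Q)\,Y'_{w,j}$. Expand $\prod_w\Phi_w$ and apply Proposition \ref{prop:moments} to each of the finitely many terms. In the limit, this replaces
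$$
Y_{w,j}\ \text{ by }\ \frac{Q^{\binom j2}}{\#\mathrm{GL}_j(\FF_Q)},\qquad
Y'_{w,j}\ \text{ by }\ \frac{1-Q^{-2}}{Q-1}\cdot\frac{Q^{\binom j2}}{\#\mathrm{GL}_j(\FF_Q)}.
$$
Consequently
$$
\lim_{d\to\infty}\EE\Big(\prod_{w\in W}\Phi_w\Big)
=\prod_{w\in W}\bigg((1+q_w^{-1}+q_w^{-2})\sum_{j=0}^J\frac{(-q_w^{-1})^j}{(1-q_w^{-1})\cdots(1-q_w^{-j})}\bigg).
$$
By \eqref{euler2}, the factor at $w$ tends to $(1-q_w^{-3})\prod_{i\geqslant3\ \mathrm{odd}}(1-q_w^{-i})$ as $J\to\infty$. Letting $W$ exhaust the closed points, we obtain the bound
$$
\frac1{\zeta(3)}\prod_{i\geqslant3\ \mathrm{odd}}(1-q^{-i})(1-q^{1-i})(1-q^{2-i})=\Omega.\qedhere
$$
\end{proof}

\subsection{Main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For fixed $h$, the block $A_3$ runs through a finite set which does not depend on $d$. So Proposition \ref{prop:smooth} gives $\limsup P(\be_h)\leqslant\Omega$. Combining Proposition \ref{prop:mass} with \eqref{uniform} and \eqref{poonen}, we get
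\begin{equation}\label{generic}
\limsup_{d\to\infty}\frac{T(\be_h)}{\#\sS_d}
\leqslant(1-q^{-1})\,\zeta(3)\,\frac{q^{-\binom h2}\,\Omega}{\gamma(h)\gamma(\infty)}
=\frac{q^{-\binom h2}}{\gamma(h)}\prod_{i\geqslant1\ \mathrm{odd}}(1-q^{-i})=q^h\pi_h.
\end{equation}
Special types are negligible by Proposition \ref{prop:negligible}. For the cyclic type, $h^0(\theta)$ tends to infinity with $d$. This proves (1).

The uniform bound \eqref{uniform} allows us to sum \eqref{generic} over $h$. By \eqref{sums}, generic types contribute at most $2+o(1)$ to the average number of theta characteristics. The cyclic type contributes $1$ for odd $d$ and $0$ for even $d$. Hence (2) follows from Proposition \ref{prop:exist}.

Now let $q$ be even. For a cubic form $g$, the equation $\kappa(g)=0$ says that the coefficient of $xyz$ is zero. This holds for all diagonal entries of $A_3$ with probability $q^{-h}$. Since Proposition \ref{prop:smooth} applies to each $A_3$ separately, we have $\limsup P^{\can}(\be_h)\leqslant q^{-h}\Omega$. Put $\tau_d(h)=T^{\can}(\be_h)/\#\sS_d$, and $\tau_d(h)=0$ for $h>d/3$. As in \eqref{generic}, we obtain
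$$
\limsup_{d\to\infty}\tau_d(h)\leqslant\pi_h.
$$
Every curve has exactly one canonical theta characteristic. By Proposition \ref{prop:negligible}, it has generic type for all but a proportion $o(1)$ of the curves. Together with \eqref{a=h0}, this gives
$$
\sum_{h\geqslant0}\tau_d(h)=1+o(1),\qquad\Prob_d\big(a(C)=h\big)=\tau_d(h)+o(1).
$$
Using \eqref{uniform} once more to exchange the upper limit and the sum, and then \eqref{sums}, we find
$$
\liminf_{d\to\infty}\tau_d(h)=1-\limsup_{d\to\infty}\sum_{h'\neq h}\tau_d(h')\geqslant1-\sum_{h'\neq h}\pi_{h'}=\pi_h.
$$
This proves (3).
\end{proof}

\subsection{Central values}\label{sec:central}

Let $r(C)$ be the order of vanishing of $L(s,C)$ at $s=\frac12$. It equals the multiplicity of $\sqrt q$ as an eigenvalue of the Frobenius endomorphism $F$ of $J_C$. It is even, because $q^{gs}L(s,C)$ is invariant under $s\mapsto1-s$, where $g$ is the genus. As in \cite{ELS}, a zero of the zeta function forces rational torsion.

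\begin{prop}\label{prop:rank}
If $q$ is odd, then $2^{r(C)}\leqslant\#J_C(k)[2]$.
\end{prop}
\begin{proof}
Write $r=r(C)$ and let $\Lambda$ be the $2$-adic Tate module of $J_C$. Then $J_C(k)[2]$ is the kernel of $F-1$ on $\Lambda/2\Lambda$. By Weil's theorem, $F$ is semisimple on $\Lambda\otimes\mathbb{Q}_2$.

If $q$ is a square, then $\Lambda'=\ker(F-\sqrt q)$ is a saturated sublattice of rank $r$. Since $\sqrt q$ is odd, $F$ acts trivially on the subspace $\Lambda'/2\Lambda'$ of $\Lambda/2\Lambda$.

If $q$ is not a square, then $-\sqrt q$ also has multiplicity $r$. So $\Lambda'=\ker(F^2-q)$ is a saturated sublattice of rank $2r$. On $\Lambda'/2\Lambda'$ we have $(F-1)^2=0$, so the kernel of $F-1$ has dimension at least $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:central}]
Suppose $q$ is odd. If $L(\frac12,C)=0$, then $r(C)\geqslant2$, so $\#J_C(k)[2]\geqslant4$. Therefore
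$$
1+3\,\Prob_d\big(L(\tfrac12,C)=0\big)\leqslant\Avg_d\#J_C(k)[2],
$$
and Theorem \ref{mainthm}(2) gives the first two cases.

Suppose $q$ is even. If $C$ is ordinary, then every eigenvalue of $F$ is a $2$-adic unit or $q$ times a $2$-adic unit. So $\sqrt q$ is not an eigenvalue, and the third case follows from Theorem \ref{mainthm}(3) with $h=0$.
\end{proof}

\begin{rmk}
For even $r\geqslant0$ we have $2^r\geqslant1+\frac32r$. So, for odd $q$, the upper limit of $\Avg_dr(C)$ is at most $\frac23$ along even degrees and at most $\frac43$ along odd degrees.
\end{rmk}

\appendix

\section{Tables}\label{tables}

The table gives the limiting proportion $\pi_h$ of smooth plane curves over $\FF_q$ with $a$-number $h$, rounded to four decimal places.

\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
$q\setminus h$ & 0 & 1 & 2 & 3\\
\hline\hline
2 & 0.4194 & 0.4194 & 0.1398 & 0.0200\\
\hline
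4 & 0.7375 & 0.2458 & 0.0164 & 0.0003\\
\hline
8 & 0.8733 & 0.1248 & 0.0020 & 0.0000\\
\hline
\end{tabular}
\end{center}

\end{document}
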